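\documentclass[11pt,oneside,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\title{Kac polynomials of curves and the symplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newenvironment{pf}{\paragraph{Proof}}{\qed\par\medskip}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\isom}{\cong}
\newcommand{\tensor}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dual}{\vee}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\h}{\mathfrak{h}}

\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Sp}{\operatorname{Sp}}
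\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sch}{\operatorname{sch}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\IH}{I\!H}

\begin{document}

\begin{abstract}
We prove Schiffmann's conjecture that the polynomial counting absolutely
indecomposable vector bundles on a curve of genus $g$ is, up to a change of
signs, the character of a representation of $\GSp(2g)$. We also treat
parabolic bundles, show that the representations fit together into free Lie
superalgebras, and use them to compute the Chow motive of the moduli space of
Higgs bundles in every rank.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a positivity property of the polynomials which count
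indecomposable vector bundles on curves over finite fields. We show that these
polynomials are characters of the group of symplectic similitudes, as
conjectured by Schiffmann, and we prove two stronger forms of this statement.
As an application we obtain the Chow motive of the moduli space of Higgs
bundles of coprime rank and degree. Formulae for this motive were previously
available in ranks at most three; we return to the earlier work below.

Fix a genus $g\geq 2$. Let $V$ be a symplectic vector space of dimension $2g$
over $\Q$, let $G=\GSp(V)$, and let $\LL$ be the one-dimensional
representation of $G$ given by the similitude character. An element of a
maximal torus of $G$ has eigenvalues $\eta_1,\dots,\eta_{2g}$ on $V$, and an
eigenvalue $q$ on $\LL$, with
\[\eta_1\eta_2=\eta_3\eta_4=\cdots=\eta_{2g-1}\eta_{2g}=q.\]
The rational character ring $R$ of $G$ consists of the Weyl-invariant Laurent
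polynomials in the $\eta_i$. It has an involution $\tau$ sending each $\eta_i$
to $-\eta_i$. The supercharacter of a representation $W$ is
\[\sch(W)=\tau(\ch W)\in R,\]
and we call an element of $R$ \emph{positive} if it is the supercharacter of a
finite-dimensional representation of $G$.

Suppose that $C$ is a curve of genus $g$ over a finite field. The action of
the geometric Frobenius on the first $\ell$-adic cohomology group of $C$
defines a conjugacy class $\Fr_C$ in $G(\Q_\ell)$, on which elements of $R$
can be evaluated. Schiffmann \cite{S1} proved that there is a unique element
\[A_{g,r}\in R\]
such that, for all $C$, the number of absolutely indecomposable vector bundles
on $C$ of rank $r$ and degree $d$ is $A_{g,r}(\Fr_C)$. It is called the Kac
polynomial. Mellit \cite{M1} simplified Schiffmann's explicit formula for it,
and proved that it does not depend on $d$. In rank one we have
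\[A_{g,1}=\prod_{i=1}^{2g}(1-\eta_i)=\sch(\Lambda^* V).\]
In higher rank the known formulae involve signs and denominators, and
positivity cannot be read off from them.

There is a similar theory for parabolic bundles. Let $\mu=(\mu^1,\dots,\mu^n)$
be a tuple of compositions of $r$. A parabolic bundle of type $\mu$ on a curve
with $n$ distinct rational points $x_1,\dots,x_n$ is a vector bundle of rank
$r$, together with a flag in the fibre at each $x_i$ whose graded pieces have
dimensions $\mu^i_1,\mu^i_2,\dots$. The absolutely indecomposable ones of any
fixed degree are counted by an element $A_{g,r,\mu}\in R$, see
\cite[Section 7]{M2}.

Finally, for $m\geq 1$ we define elements $I_{g,m,k}\in R$ by
\begin{equation}
\label{defI}
1-\sum_{k\geq 1} I_{g,m,k}\,t^k=\Exp\Big(-\sum_{k\geq 1}A_{g,km}\,t^k\Big).
\end{equation}
Here $\Exp(f)=\exp(\sum_{j\geq 1}\psi_j(f)/j)$, where $\psi_j$ raises $t$ and
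all the $\eta_i$ to the $j$th power. For example,
\[I_{g,m,1}=A_{g,m},\qquad
I_{g,m,2}=A_{g,2m}-\tfrac{1}{2}\big(A_{g,m}^2-\psi_2(A_{g,m})\big).\]

Write $M_{r,d}$ for the moduli space of semistable Higgs bundles of rank $r$
and degree $d$ on a complex curve of genus $g$. It has dimension $2p(r)$,
where
\[p(r)=1+(g-1)r^2.\]
We shall prove the following.

\begin{thm}
\label{main}
Let $g\geq 2$ and $r,m\geq 1$.
\begin{itemize}
\item[(a)] The graded vector space
\[\bA_{g,r}=H^*_c(M_{r,1},\Q)\tensor\LL^{-p(r)}\]
is canonically a representation of $G$, and $A_{g,r}=\sch(\bA_{g,r})$.

\item[(b)] The parabolic Kac polynomials $A_{g,r,\mu}$ are all positive.

\item[(c)] The elements $I_{g,m,k}$ are positive. If $\bI_{g,m,k}$ are the
corresponding representations, there is a graded $G$-equivariant isomorphism
\[\bigoplus_{k\geq 1}\bA_{g,km}\isom\Lie\Big(\bigoplus_{k\geq 1}\bI_{g,m,k}\Big),\]
where the right-hand side is the free Lie superalgebra.
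\end{itemize}
\end{thm}

Part (a) was conjectured by Schiffmann \cite[Conj.\ 1.6]{S2}. The cases of the
conjecture which we have excluded are elementary. In rank $0$, and in genus
$1$ by Atiyah's classification, the representation is $\Q\oplus V\oplus\LL$,
and in genus $0$ the only indecomposable vector bundles are line bundles.
Schiffmann had proved the weaker statement that $\tau(A_{g,r})$ is a sum of
monomials in the $\eta_i$, and so is the character of a representation of the
maximal torus \cite{S1}. Parts (a) and (b) are analogues for curves of Kac's
positivity conjecture for quivers, proved in \cite{CV,HLR}. Part (c) is
modelled on the positivity of the Bozec--Schiffmann polynomials \cite{BS} of a
quiver with one vertex and $g$ loops, proved in \cite{DHS}.

The irreducible representations of $G$ are the $V_\lambda\tensor\LL^j$, where
$j\in\Z$, and $V_\lambda\subset V^{\tensor|\lambda|}$ is the symplectic Schur
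module of a partition $\lambda$ with at most $g$ parts. By Theorem
\ref{main}(a) we can write
\begin{equation}
\label{mult}
A_{g,r}=\sum_{\lambda,j} a_{\lambda,j}\cdot q^j\sch(V_\lambda),
\qquad a_{\lambda,j}\in\Z_{\geq 0}.
\end{equation}
For a complex curve $C$ there is a corresponding summand $\h_\lambda(C)$ of
the Chow motive $\h^1(C)^{\tensor|\lambda|}$; we recall its construction in
Section \ref{motives}. The next result gives the integers $a_{\lambda,j}$ a
geometric meaning.

\begin{thm}
\label{motive}
Let $C$ be a complex curve of genus $g\geq 2$, and suppose that $r$ and $d$
are coprime. Then there is an isomorphism of rational Chow motives
\[\h(M_{r,d})\isom\bigoplus_{\lambda,j}
\Big(\h_\lambda(C)\tensor\LL^{\,p(r)-j-|\lambda|}\Big)^{\oplus a_{\lambda,j}}.\]
\end{thm}

Hoskins and Pepin Lehalleur \cite{HP} showed that the motive of $M_{r,d}$ is a
summand of the motive of a power of $C$, and together with Fu they computed it
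in ranks $2$ and $3$ \cite{FHP1,FHP2}. In arbitrary rank the class of the
moduli stack in a completed Grothendieck ring was found by Fedorov, Soibelman
and Soibelman \cite{FSS}. Such a class is a virtual expression, and it is the
positivity in \eqref{mult} which allows us to write down an actual motive.

Our proofs are short, because they rest on several deep theorems which we
state as they are needed. The common idea is to let the curve vary, so that
the group $G$ appears as a monodromy group or as a Mumford--Tate group. Part
(a) uses Markman's generators for the cohomology of $M_{r,d}$ \cite{Ma}. It is
well known that these force the mapping class group to act through
$\Sp(2g,\Z)$, and in rank two the resulting representation was determined by
Hausel and Thaddeus \cite{HT2}; the point here is to identify its character
with the Kac polynomial. Part (b) uses no generators. It comes from a general
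criterion, Proposition \ref{criterion}, which extends the purity argument of
Crawley-Boevey and Van den Bergh \cite{CV} from polynomials in $q$ to elements
of $R$. Part (c) depends on the work of Davison, Hennecart and Schlegel Mejia
\cite{DHS} on cohomological Hall algebras, and on a theorem of Kinjo and
Koseki \cite{KK}. We do not obtain a manifestly positive combinatorial rule
for the $a_{\lambda,j}$.

\smallskip
\noindent {\bf Notation} Curves are smooth, projective and geometrically
connected, of genus $g\geq 2$. Cohomology of complex varieties, Chow groups
and motives are taken with rational coefficients. Cohomology of a variety over
a finite field means $\ell$-adic cohomology over the algebraic closure, for a
fixed prime $\ell$ different from the characteristic. The symbol $\LL$ denotes
the similitude character, and also, according to context, the Lefschetz
motive, or $\Q(-1)$ or $\Q_\ell(-1)$ placed in degree $2$.

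\section{Preliminaries}

Here we fix a family of curves with large monodromy, and recall what we need
about Higgs bundles.

\subsection{Representations}

Every representation $W$ of $G$ is graded, the piece of degree $i$ being the
subspace on which a scalar $t\in G$ acts by $t^i$. Thus $V$ has degree $1$ and
$\LL$ has degree $2$. We regard $W$ as a super vector space using the parity
of this degree, so that $\sch(W)$ is the supertrace. Symmetric algebras and
free Lie algebras are always formed with the corresponding sign rule.

Fix a unimodular symplectic lattice $V_\Z\subset V$. A marking of a complex
curve $C$ is a symplectic isomorphism $V_\Z\isom H^1(C,\Z)$. It identifies the
cohomology of $C$ with the representation
\[H=\Q\oplus V\oplus\LL.\]
The subgroup $\Sp(V_\Z)$ is Zariski dense in $\Sp(V)$, and as an algebraic
group $G$ is generated by $\Sp(V)$ and the scalars. Hence a graded subspace of
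a representation of $G$ is a subrepresentation as soon as it is preserved by
$\Sp(V_\Z)$.

\subsection{A family of curves}
\label{family}

For $n\geq 1$ let $S_n$ be the scheme over $\Z[1/\ell]$ parameterizing
tricanonically embedded curves of genus $g$ with $n$ distinct marked points,
and let $\CC\to S_n$ be the universal curve. The scheme $S_n$ is irreducible,
and smooth of finite type over $\Z[1/\ell]$, and the manifold $S_n(\C)$ is
connected \cite{DM}. The fundamental group of $S_n(\C)$ surjects onto the
mapping class group of a closed surface of genus $g$, and therefore onto
$\Sp(V_\Z)$.

Let $U\subset S_n$ be a non-empty open subscheme. Choose a base point in
$U(\C)$ and a marking of the corresponding curve. The first cohomology groups
of the fibres of $\CC$ then define a homomorphism
\[\rho\colon\pi_1(U)\lra G(\Q_\ell)\]
on the \'etale fundamental group. Its composite with the similitude character
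is $\Q_\ell(-1)$, and it takes a geometric Frobenius element $F_s$ at a closed
point $s\in U$ into the class $\Fr_{\CC_s}$.

\begin{lemma}
\label{dense}
The image of $\rho$ is Zariski dense in $G$, and the conjugates of the
elements $F_s$ are dense in $\pi_1(U)$. In particular, an element of $R$ which
vanishes on $\Fr_{\CC_s}$ for every closed point $s\in U$ is zero.
\end{lemma}

\begin{pf}
Since $U(\C)$ is the complement of a proper closed subvariety of $S_n(\C)$,
its fundamental group still surjects onto $\Sp(V_\Z)$. Thus the Zariski
closure of the image of $\rho$ contains $\Sp(V)$. The cyclotomic character has
infinite image on $\pi_1(U)$, so this closure is the whole of $G$. The second
claim is the Chebotarev density theorem \cite{Se}, and the third follows from
the first two by continuity.
\end{pf}

\subsection{Higgs bundles}
\label{higgs}

A Higgs bundle on a curve $C$ is a vector bundle $E$ together with a map
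$E\to E\tensor\omega_C$. Suppose that $r$ and $d$ are coprime. Then
semistability and stability coincide, and there is a quasi-projective relative
moduli scheme
\[f\colon\M\lra S_1\]
whose fibres are the moduli spaces of stable Higgs bundles of rank $r$ and
degree $d$ on the fibres of $\CC$, see \cite{Ni,La}. Because $\CC\to S_1$ has
a section, there is a universal bundle $\mathcal{E}$ on $\M\times_{S_1}\CC$,
and we fix one.

In characteristic zero the morphism $f$ is smooth of relative dimension
$2p(r)$. By non-abelian Hodge theory its complex fibres are all diffeomorphic
to the same twisted character variety (see e.g.\ \cite{HT1}), so their Betti
numbers are equal. We shall use the following two theorems.

\begin{thm}[Markman \cite{Ma}]
\label{markman}
For each $s\in S_1(\C)$, the ring $H^*(\M_s)$ is generated by the K\"unneth
components of the Chern classes of the universal bundle on $\M_s\times\CC_s$.
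\end{thm}

\begin{thm}[Schiffmann \cite{S1}]
\label{count}
Let $k$ be a finite field whose characteristic is sufficiently large in terms
of $g$, $r$ and $d$. Then for each $s\in S_1(k)$
\[|\M_s(k)|=|k|^{p(r)}\cdot A_{g,r}(\Fr_{\CC_s}).\]
\end{thm}

\section{The symplectic action}
\label{action}

In this section we construct the action of $G$ on the cohomology of the moduli
space of Higgs bundles, and prove the first part of Theorem \ref{main}.
Throughout, $r$ and $d$ are coprime and $p=p(r)$.

\subsection{Tautological classes}

Given a sequence $\mathbf{k}=(k_1,\dots,k_n)$ of positive integers with sum
$|\mathbf{k}|$, consider the cycle
\[\gamma_{\mathbf{k}}=\prod_{i=1}^n \pi_i^*\ch_{k_i}(\mathcal{E})
\in\CH^{|\mathbf{k}|}(\M\times_{S_1}\CC^n).\]
Here $\CC^n$ is the fibre power over $S_1$, the $\pi_i$ are the projections to
$\M\times_{S_1}\CC$, and $\ch_k$ is the $k$th component of the Chern
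character. Define a finite-dimensional representation of $G$ by
\[T=\bigoplus_{\mathbf{k}} H^{\tensor n}\tensor\LL^{|\mathbf{k}|-n},\]
where the sum is over sequences with $0\leq n\leq 4p$ and all $k_i\leq r$.

Let $s\in S_1(\C)$, and choose a marking of $\CC_s$. Viewed as correspondences
from $\CC_s^n$ to $\M_s$, the cycles $\gamma_{\mathbf{k}}$ define a map of
graded vector spaces
\begin{equation}
\label{taut}
a_s\colon T\lra H^*(\M_s).
\end{equation}
Its image is spanned by the products of at most $4p$ K\"unneth components of
the classes $\ch_1(\mathcal{E}),\dots,\ch_r(\mathcal{E})$. The cohomology of
$\M_s$ vanishes above degree $4p$, so by Theorem \ref{markman} the map $a_s$
is surjective.

\begin{prop}
\label{kernel}
The kernel of $a_s$ is a subrepresentation $K\subset T$ which depends neither
on $s$ nor on the marking.
\end{prop}

\begin{pf}
There is a dense Zariski open subset $U\subset S_1(\C)$ over which $f$ is a
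topological fibre bundle. The cycles $\gamma_{\mathbf{k}}$ are defined on the
whole family, so over $U$ the maps $a_s$ form a morphism of local systems.
Since $\pi_1(U)$ surjects onto $\Sp(V_\Z)$, any two marked fibres of $\CC$
over $U$ are related by parallel transport along a path. Hence the kernel is
the same subspace $K$ for all $s\in U$ and all markings. In particular $K$ is
preserved by $\Sp(V_\Z)$. It is also graded, and so is a subrepresentation.

Now take any $s\in S_1(\C)$, and choose a compact subset $Z\subset\M_s$
supporting cycles which span $H_*(\M_s)$. Since $f$ is a submersion, there is
a small ball $B$ around $s$ and a continuous map $Z\times B\to\M(\C)$ over $B$
extending the inclusion of $Z$. Extend the marking over $B$. An element
$x\in T$ then defines a cohomology class on $f^{-1}(B)$ which restricts to
$a_t(x)$ on each fibre $\M_t$, and its pullback to $Z\times\{t\}$ is
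independent of $t\in B$. If $x\in K$, taking $t\in B\cap U$ shows that
$a_s(x)$ vanishes on every cycle in $Z$, and hence is zero.

Thus $K\subset\ker(a_s)$. Equality holds because all the maps \eqref{taut} are
surjective, and the dimension of $H^*(\M_s)$ is independent of $s$.
\end{pf}

It follows that for every marked complex curve
\begin{equation}
\label{rep}
H^*(M_{r,d})=T/K
\end{equation}
is a representation of $G$. The action does not depend on the choices made,
since it is the unique algebraic action in which $\Sp(V_\Z)$ acts by monodromy
and a scalar $t$ acts on $H^i$ by $t^i$. Poincar\'e duality gives an action on
cohomology with compact supports, for which
\begin{equation}
\label{pd}
H^*_c(M_{r,d})\tensor\LL^{-p}=(T/K)^\dual\tensor\LL^{p}.
\end{equation}

\subsection{Frobenius}

To identify the character of \eqref{pd} we reduce modulo primes.

\begin{prop}
\label{frob}
There is an identity $A_{g,r}=\sch\big((T/K)^\dual\tensor\LL^p\big)$ in $R$.
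\end{prop}

\begin{pf}
By generic base change \cite{De2} there is a non-empty open subscheme
$U\subset S_1$ over which $f$ is smooth of relative dimension $2p$, and the
sheaves $R^if_*\Q_\ell$ are lisse and commute with base change. After
inverting finitely many primes we can also assume that Theorem \ref{count}
applies at all closed points of $U$.

The $\ell$-adic classes of the cycles $\gamma_{\mathbf{k}}$ define a morphism
of lisse sheaves on $U$. Taking its stalk at a complex base point $s_0$ gives
a $\pi_1(U)$-equivariant map
\[T\tensor\Q_\ell\lra H^*(\M_{s_0},\Q_\ell),\]
which by the comparison theorem is $a_{s_0}\tensor\Q_\ell$. The group
$\pi_1(U)$ acts on the source through $\rho$. By Proposition \ref{kernel} the
sheaf $\bigoplus_i R^if_*\Q_\ell$ is therefore the one obtained from the
representation $T/K$ by composing with $\rho$.

Let $s\in U$ be a closed point with residue field $k$. We have just shown that
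$F_s$ acts on $H^*(\M_s)$ as $\Fr_{\CC_s}$ acts on $T/K$. By Poincar\'e
duality and the trace formula,
\[|\M_s(k)|=\sch\big((T/K)^\dual\tensor\LL^{2p}\big)(\Fr_{\CC_s}).\]
Comparing this with Theorem \ref{count} shows that the two sides of the
required identity agree on $\Fr_{\CC_s}$. The result follows from Lemma
\ref{dense}.
\end{pf}

Taking $d=1$ and using \eqref{pd} proves Theorem \ref{main}(a). A
representation of $G$ is determined by its character, so for every $d$ coprime
to $r$ we also obtain
\begin{equation}
\label{coh}
H^*(M_{r,d})\isom\bA_{g,r}^\dual\tensor\LL^{p(r)}.
\end{equation}

\section{Parabolic bundles}

In this section we give a criterion for positivity which requires no knowledge
of generators for cohomology rings, and apply it to parabolic bundles.

\subsection{A positivity criterion}

A variety $Y$ over a finite field $k$ is called pure if the eigenvalues of
Frobenius on $H^i_c(Y)$ are algebraic numbers all of whose conjugates have
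absolute value $|k|^{i/2}$.

\begin{prop}
\label{criterion}
Let $U\subset S_n$ be a non-empty open subscheme, and let $f\colon Y\to U$ be
a separated morphism of finite type whose fibres over closed points are pure.
Suppose that $P\in R$ satisfies
\[|Y_s(k)|=P(\Fr_{\CC_s})\]
for all finite fields $k$ and all $s\in U(k)$. Then $P$ is positive.
\end{prop}

\begin{pf}
Shrinking $U$, we can assume that each sheaf $R^if_!\Q_\ell$ is lisse, and so
corresponds to a representation $W_i$ of $\pi_1(U)$. Write $P=\sum_i P_i$,
with $P_i$ homogeneous of degree $i$ in the variables $\eta_j$.

Let $s\in U$ be a closed point with residue field $k$. Applying the hypothesis
to all finite extensions of $k$, the trace formula gives
\[\sum_i(-1)^i\tr(F_s^e\,|\,W_i)=\sum_i P_i\big(\rho(F_s)^e\big)
\quad\text{for all }e\geq 1.\]
On each side the $i$th term is a linear combination of sequences
$e\mapsto\alpha^e$ with $|\alpha|=|k|^{i/2}$. This holds on the left by
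purity, and on the right by the Riemann hypothesis for curves. Such sequences
are linearly independent for distinct $\alpha$, so the $i$th terms agree.
Hence
\[\tr(F_s\,|\,W_i)=\tau(P_i)\big(\rho(F_s)\big).\]
By Lemma \ref{dense} and continuity, the character of $W_i$ is
$\tau(P_i)\circ\rho$.

Now write $\tau(P_i)=\sum_W m_W\ch(W)$, where $W$ runs over the irreducible
representations of $G$ and $m_W\in\Q$. Since $\rho$ has Zariski dense image,
these restrict to absolutely irreducible and pairwise non-isomorphic
representations of $\pi_1(U)$. The characters of distinct absolutely
irreducible representations of a group are linearly independent. It follows
that $m_W$ is the multiplicity of $W\tensor\Q_\ell$ as a composition factor of
$W_i$, and so is a non-negative integer.
\end{pf}

\subsection{Parabolic Higgs bundles}

Fix a type $\mu=(\mu^1,\dots,\mu^n)$. A parabolic Higgs bundle is a parabolic
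bundle $E$ together with a map
\[E\lra E\tensor\omega_C(x_1+\cdots+x_n)\]
whose residue at each $x_i$ preserves the flag and vanishes on its graded
pieces. We take $E$ of degree $1$, and choose the parabolic weights generic
and very small. Semistability is then equivalent to stability, and means that
every proper nonzero invariant subbundle has slope less than $1/r$.

By work of Yokogawa \cite{Y1,Y2} the stable objects have a quasi-projective
relative moduli scheme $\M_\mu\to S_n$. In characteristic zero it is smooth
over $S_n$ of relative dimension $2p(\mu)$, where
\[p(\mu)=p(r)+\sum_{i=1}^n\sum_{a<b}\mu^i_a\mu^i_b,\]
and its Hitchin map is proper. The point count is given by the following
theorem; see also \cite{DGT}.

\begin{thm}[Mellit {\cite[Section 7]{M2}}]
\label{mellit}
For each finite field $k$ and each $s\in S_n(k)$
\[|\M_{\mu,s}(k)|=|k|^{p(\mu)}\cdot A_{g,r,\mu}(\Fr_{\CC_s}).\]
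\end{thm}

Theorem \ref{main}(b) is now easily deduced. Choose a non-empty open subscheme
$U\subset S_n$ over which $\M_\mu$ is smooth and the Hitchin map is proper.
Scaling the Higgs field defines an action of $\Gm$ on each fibre, and the
Hitchin map is equivariant for an action with positive weights on its target.
Hence the fixed locus is projective, and every point has a limit as the
scaling parameter tends to $0$. A smooth quasi-projective variety with such an
action is pure \cite[Appendix A]{CV}. Proposition \ref{criterion} and Theorem
\ref{mellit} show that $q^{p(\mu)}A_{g,r,\mu}$ is positive, and tensoring the
corresponding representation with $\LL^{-p(\mu)}$ gives the result.

\section{Free Lie superalgebras}

The last part of Theorem \ref{main} involves the singular moduli spaces for
which the rank and degree are not coprime. We handle these using Hodge theory.

\subsection{Hodge structures}

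Let $C$ be a marked complex curve. The Hodge structure on $H^1(C)$ is given by
a homomorphism from the Deligne torus to $G_{\mathbb{R}}$. Each representation
$W$ of $G$ therefore determines a graded Hodge structure $W(C)$, whose part of
degree $i$ is pure of weight $i$. The map \eqref{taut} is defined by algebraic
cycles, and so is a morphism of mixed Hodge structures. Thus \eqref{coh} gives
an isomorphism of graded Hodge structures
\begin{equation}
\label{hodge}
H^*(M_{r,1})\tensor\LL^{-p(r)}\isom\bA_{g,r}^\dual(C).
\end{equation}

\begin{lemma}
\label{mt}
If $C$ is very general, the tensor functor $W\mapsto W(C)$ is fully faithful,
and every Hodge substructure of $W(C)$ is a subrepresentation of $W$.
\end{lemma}

\begin{pf}
For very general $C$ the Mumford--Tate group of $H^1(C)$ contains a subgroup
of finite index in the monodromy group \cite[Prop.\ 7.5]{De1}, and hence
contains $\Sp(V)$. It also contains the scalars, so it is equal to $G$. Both
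claims then follow from the definition of the Mumford--Tate group.
\end{pf}

\subsection{Cohomological Hall algebras}

Fix coprime integers $m\geq 1$ and $d$. Let $\mathfrak{M}_k$ be the stack of
semistable Higgs bundles on $C$ of rank $km$ and degree $kd$, and let
$\mathbb{D}\Q$ denote its dualizing complex. The cohomological Hall algebra of
slope $d/m$ is
\[\mathcal{H}=\bigoplus_{k\geq 0}
H^*(\mathfrak{M}_k,\mathbb{D}\Q)\tensor\LL^{(g-1)k^2m^2}.\]
It is a mixed Hodge structure graded by $k$ and by cohomological degree. We
define two more such objects, $J=\bigoplus_{k\geq 1}J_k$ and
$B=\bigoplus_{k\geq 1}B_k$, by
\[J_k=\IH^*(M_{km,kd})\tensor\LL^{-p(km)},\qquad
B_k=H^*(M_{km,1})\tensor\LL^{-p(km)}.\]

\begin{thm}
\label{coha}
There are isomorphisms of bigraded mixed Hodge structures
\begin{itemize}
\item[(a)] $\mathcal{H}\isom\Sym\big(\Lie(J)\tensor H^*(B\Gm)\big)$,
\item[(b)] $\mathcal{H}\isom\Sym\big(B\tensor H^*(B\Gm)\big)$.
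\end{itemize}
\end{thm}

Part (a) is due to Davison, Hennecart and Schlegel Mejia \cite{DHS}. It
combines their PBW theorem with their result that, for $g\geq 2$, the BPS Lie
algebra is free on intersection cohomology. Part (b) is due to Kinjo and
Koseki \cite{KK}. It combines their integrality theorem with the independence
of BPS cohomology of the degree.

\begin{lemma}
\label{free}
There is an isomorphism of bigraded Hodge structures $\Lie(J)\isom B$.
\end{lemma}

\begin{pf}
We compare the pieces of degree $k$ by induction. For any
$X=\bigoplus_{k\geq 1}X_k$, the $k$th piece of $\Sym(X\tensor H^*(B\Gm))$ is
the direct sum of $X_k\tensor H^*(B\Gm)$ and an object depending only on
$X_1,\dots,X_{k-1}$. All the pieces which occur here are bounded below, and
finite-dimensional in each cohomological degree. By Theorem \ref{coha} and the
induction hypothesis,
\[\Lie(J)_k\tensor H^*(B\Gm)\quad\text{and}\quad B_k\tensor H^*(B\Gm)\]
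have the same composition factors in each degree. Since
$H^*(B\Gm)=\bigoplus_{j\geq 0}\LL^j$, multiplying their classes by $1-\LL$
shows that the same is true of $\Lie(J)_k$ and $B_k$.

By \eqref{hodge}, the part of $B_k$ of cohomological degree $i$ is pure of
weight $i$, so this also holds for $\Lie(J)_k$. Polarizable pure Hodge
structures form a semisimple category, and hence $\Lie(J)_k\isom B_k$.
\end{pf}

We can now complete the proof of Theorem \ref{main}. Take $C$ to be very
general. The Hodge structure $J_k$ is a direct summand of $\Lie(J)_k$, and so,
by Lemma \ref{free} and \eqref{hodge}, of $\bA_{g,km}^\dual(C)$. Lemma
\ref{mt} shows that there is a representation $\bI_{g,m,k}$ of $G$ with
\[J_k\isom\bI_{g,m,k}^\dual(C),\]
and that the isomorphism of Lemma \ref{free} is $G$-equivariant. The free Lie
superalgebra is a direct sum of Schur functors, and so commutes with graded
duals up to isomorphism. Dualizing therefore gives
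\[\bigoplus_{k\geq 1}\bA_{g,km}\isom
\Lie\Big(\bigoplus_{k\geq 1}\bI_{g,m,k}\Big).\]
By the PBW theorem, the symmetric algebra of the right-hand side is isomorphic
as a graded representation to the tensor algebra on the $\bI_{g,m,k}$. Taking
supercharacters,
\[\Exp\Big(\sum_{k\geq 1}A_{g,km}\,t^k\Big)
=\Big(1-\sum_{k\geq 1}\sch(\bI_{g,m,k})\,t^k\Big)^{-1}.\]
Comparison with \eqref{defI} shows that $I_{g,m,k}=\sch(\bI_{g,m,k})$, as
required.

\section{Motives}
\label{motives}

In this section we lift the isomorphism \eqref{coh} to Chow motives. The curve
$C$ is now an arbitrary marked complex curve, and motives are contravariant.

\subsection{Motives generated by a curve}

Choosing a point of $C$ gives a decomposition
\[\h(C)=\mathbf{1}\oplus\h^1(C)\oplus\LL.\]
Call a Chow motive \emph{basic} if it is a finite direct sum of motives
$\h^1(C)^{\tensor n}\tensor\LL^j$ with $n\geq 0$ and $j\in\Z$. The cohomology
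of a basic motive is a representation of $G$. Let $\mathcal{A}$ be the full
subcategory of Chow motives consisting of direct summands of basic motives.
The following facts are standard.

\begin{lemma}
\label{lift}
\begin{itemize}
\item[(a)] For $X\in\mathcal{A}$, the kernel of $\End(X)\to\End(H^*(X))$ is a
nil ideal.
\item[(b)] A morphism in $\mathcal{A}$ which induces an isomorphism on
cohomology is an isomorphism.
\item[(c)] If $X$ and $Y$ are basic, then every $G$-equivariant map
$H^*(X)\to H^*(Y)$ is induced by a morphism $X\to Y$.
\end{itemize}
\end{lemma}

\begin{pf}
The objects of $\mathcal{A}$ are finite-dimensional in the sense of Kimura, so
(a) follows from \cite{Ki}.

Up to Tate twist, the objects of $\mathcal{A}$ are sums of summands of motives
of powers of the Jacobian of $C$. Homological and numerical equivalence
therefore agree for them \cite{Li}, and the quotient of $\mathcal{A}$ by
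homological equivalence is abelian and semisimple \cite{Ja}. Cohomology is
faithful on this quotient, so a morphism as in (b) has zero kernel and
cokernel there, and becomes invertible. By (a) it is already invertible in
$\mathcal{A}$.

For (c), the first fundamental theorem of invariant theory shows that the
equivariant maps between representations $V^{\tensor n}\tensor\LL^j$ are
generated by permutations of the factors, the symplectic form
$V\tensor V\to\LL$, and the dual tensor $\LL\to V\tensor V$. Up to sign these
are induced by permutations, by the cup product, and by the middle component
of the diagonal of $C$.
\end{pf}

Choose a $G$-equivariant projector of $V^{\tensor|\lambda|}$ onto $V_\lambda$.
By part (c) it is induced by an endomorphism of $\h^1(C)^{\tensor|\lambda|}$,
and by part (a) this endomorphism can be taken to be idempotent. Its image is
the motive $\h_\lambda(C)$. It has cohomology $V_\lambda$, and by parts (b)
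and (c) it is independent of the choices up to isomorphism. Decompositions of
this kind are studied in much greater generality by Ancona \cite{An}.

\subsection{The motive of the moduli space}

Let $r$ and $d$ be coprime and write $M=M_{r,d}$. Although $M$ is not
projective, it has a Chow motive by the following result.

\begin{thm}[Hoskins and Pepin Lehalleur \cite{HP}]
\label{hpl}
The Voevodsky motive of $M$ is a direct summand of the motive of a power of
$C$.
\end{thm}

Chow motives embed fully faithfully, reversing arrows, in Voevodsky's
category. Theorem \ref{hpl} thus defines an object $\h(M)\in\mathcal{A}$ with
cohomology $H^*(M)$. Since $M$ is smooth, there are identifications
\[\Hom\big(\h(C^n)\tensor\LL^{c-n},\h(M)\big)=\CH^c(M\times C^n),\]
compatible with the action of correspondences on cohomology.

We now prove Theorem \ref{motive}. The cycles $\gamma_{\mathbf{k}}$ of Section
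\ref{action} define a morphism
\[\alpha\colon X=\bigoplus_{\mathbf{k}}
\h(C)^{\tensor n}\tensor\LL^{|\mathbf{k}|-n}\lra\h(M).\]
The motive $X$ is basic, and on cohomology $\alpha$ is the $G$-equivariant
surjection $T\to T/K$ of \eqref{rep}. Because $G$ is reductive, this
surjection has an equivariant section.

Let $N$ be the motive on the right-hand side of Theorem \ref{motive}. Using
\eqref{mult}, \eqref{coh} and the isomorphisms
$V_\lambda^\dual\isom V_\lambda\tensor\LL^{-|\lambda|}$, we see that
$H^*(N)\isom T/K$ as representations of $G$. The section therefore gives an
equivariant map
\[H^*(N)\lra H^*(X).\]
By construction $N$ is a summand of a basic motive, cut out by a projector
which is equivariant on cohomology. Lemma \ref{lift}(c) then shows that this
map is induced by a morphism $\beta\colon N\to X$. The composite
\[\alpha\circ\beta\colon N\lra\h(M)\]
is a morphism in $\mathcal{A}$ inducing an isomorphism on cohomology. By Lemma
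\ref{lift}(b) it is an isomorphism, and this completes the proof.

\subsection{An example}

Take $g=2$ and put $e=\eta_1+\cdots+\eta_4$. The rank two formula in
\cite[Section 1.2]{S2} simplifies to
\[A_{2,2}=A_{2,1}\cdot(q+1)(q^2-e+2),\]
and hence
\[\bA_{2,2}\isom\Lambda^*V\tensor(\LL\oplus\Q)\tensor
(\LL^2\oplus V\oplus\Q^{\oplus 2}).\]
Since $\frac{1}{2}(A_{2,1}^2-\psi_2(A_{2,1}))=-A_{2,1}\cdot(q+1)e$, the
summand involving the last factor $V$ is the contribution of Lie brackets of
elements of rank one. What remains is the space of new generators
\[\bI_{2,1,2}\isom\Lambda^*V\tensor(\LL\oplus\Q)\tensor
(\LL^2\oplus\Q^{\oplus 2}).\]
Here $p(2)=5$, and Theorem \ref{motive} takes the form
\[\h(M_{2,1})\isom\h(\operatorname{Jac}C)\tensor(\mathbf{1}\oplus\LL)\tensor
\big(\mathbf{1}\oplus(\h^1(C)\tensor\LL)\oplus(\LL^2)^{\oplus 2}\big).\]

\end{document}
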